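\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cd}{\mathsf{cd}}
\newcommand{\CD}{\overline{\mathsf{cd}}}
\newcommand{\Tr}{\textsc{Translates}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\interior}{int}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{A Characterization of Cover-Decomposable Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A convex body is \emph{cover-decomposable} if every sufficiently thick covering by its translates splits into two coverings. Pach asked in 1980 whether all planar convex bodies have this property; polygons are known to have it, and the disc is known not to. We determine exactly which bodies do. A planar convex body is cover-decomposable if and only if some finite set of its boundary points meets every pair of parallel supporting lines. In that case every $\delta$-fold covering splits into $\Omega(\delta)$ coverings, with a constant that depends only on the number of these points. Thus the half-disc is cover-decomposable and all convex $n$-gons obey a common bound, which answers two questions of Pach and P\'alv\"olgyi. We also show that in dimension three or more, every convex body admits arbitrarily thick indecomposable coverings of finite point sets.
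\end{abstract}

\section{Introduction}
Fix a convex body $C$, and suppose that a set of points is covered $\delta$ times over by translates of $C$. If $\delta$ is large enough in terms of $C$, can the translates be divided into two groups, each of which covers all the points? Pach~\cite{Pach80} asked this for planar bodies, and the study of cover-decomposition grew out of his question.

Both answers occur. For convex polygons the answer is yes~\cite{PT10}, and one can even find $\Omega(\delta)$ disjoint covers~\cite{GV11}. For the disc it is no~\cite{PP16}. One might guess that a curved piece of boundary is what causes the trouble, but the following example, a special case of our results, shows otherwise. Cut a disc along a chord that misses its centre. Then the answer is no for the larger piece and yes for the smaller piece. The difference is that the larger piece has two curved arcs facing each other, whereas of any two parallel supporting lines of the smaller piece, one passes through a corner.

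We show that this is the only distinction that matters. This settles Pach's question for every convex body, with no assumption on the boundary.

\subsection{Terminology and Notation}\label{sec:terms}
We use the notation of Bollob\'as, Pritchard, Rothvo\ss\ and Scott~\cite{BPRS13}. Hypergraphs are finite and may have repeated edges. The \emph{cover-decomposition number} $\cd(H)$ is the largest number of parts into which the edges of $H$ can be divided so that each part covers all vertices. For a family $\F$ of hypergraphs and an integer $\delta\ge1$, we write $\CD(\F,\delta)$ for the least value of $\cd(H)$ over all $H\in\F$ of minimum degree at least $\delta$. The family is \emph{cover-decomposable} if $\CD(\F,\delta)\ge2$ for some $\delta$. In the dual hypergraph, a decomposition into $k$ covers becomes a \emph{polychromatic} $k$-colouring, in which every edge has a vertex of every colour.

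A \emph{convex body} is a compact convex set $C\subset\R^d$ with nonempty interior. Let $\Tr(C)$ be the family of hypergraphs whose vertex set is a finite subset of $\R^d$ and whose edges are cut out by translates of $C$. Since $v\in C+p$ is equivalent to $-p\in C-v$, this family is closed under duality. So we may either decompose a family of translates or colour a set of points.

In any such hypergraph we can enlarge $C$ slightly without changing any incidence, so that no point lies on the boundary of any of the chosen translates, and then rescale. After this, small perturbations of the points and translates change nothing. We may therefore assume that the points are distinct and in general position. For the same reason, using $\interior C$ in place of $C$ gives the same family.

\begin{definition}
A set $Z\subseteq\partial C$ \emph{pins} the convex body $C$ if, of any two distinct parallel supporting hyperplanes of $C$, at least one contains a point of $Z$. We call $C$ \emph{pinned} if some finite set pins it.
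\end{definition}

A polygon is pinned by its vertices, a half-disc by its two corners, and a Reuleaux triangle by its three corners. A planar body with differentiable boundary is never pinned, and a centrally symmetric one is pinned only if it is a polygon.

\subsection{Results}
In Sections~\ref{sec:caps} and~\ref{sec:pinned} we prove that pinned planar bodies are cover-decomposable, with a bound that is linear in $\delta$.

\begin{theorem}\label{thm:pos}
There are constants $\alpha_n=2^{O(n^2)}$ such that every planar convex body $C$ pinned by $n$ points satisfies
$$\CD(\Tr(C),\delta)\ge\lfloor\delta/\alpha_n\rfloor.$$
Moreover, every $\alpha_nk$-fold covering of the plane by translates of $\interior C$ splits into $k$ coverings.
\end{theorem}

\noindent The order of growth in $\delta$ is optimal, as $\cd$ never exceeds the minimum degree. In Section~\ref{sec:unpinned} we prove the converse.

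\begin{theorem}\label{thm:neg}
If a convex body $C\subset\R^d$ is not pinned, then $\CD(\Tr(C),\delta)=1$ for all $\delta$. If in addition $d=2$, then for every $\delta$ there is a $\delta$-fold covering of the whole plane by translates of $\interior C$ that does not split into two coverings.
\end{theorem}

\noindent Together these give the characterization.

\begin{corollary}\label{cor:char}
For a planar convex body $C$ the following are equivalent:
\begin{enumerate}[(i)]
\item $C$ is pinned;
\item $\Tr(C)$ is cover-decomposable;
\item $\CD(\Tr(C),\delta)=\Omega(\delta)$;
\item for some $\delta$, every $\delta$-fold covering of the plane by translates of $\interior C$ splits into two coverings.
\end{enumerate}
\end{corollary}

Pach and P\'alv\"olgyi asked whether the half-disc satisfies (iv) \cite[Problem~9.1]{PP16}. They also asked whether a single value of $\delta$ in (iv) serves all convex $n$-gons, noting that this was open already for $n=4$ \cite[Problem~4]{PP16}. Theorem~\ref{thm:pos} answers both questions affirmatively. It also shows that a strictly convex body can be cover-decomposable. The equivalence of (ii) and (iii) confirms, for translates of planar convex bodies, the hypothesis discussed at the end of~\cite{BPRS13} that cover-decomposability implies linear growth.

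Section~\ref{sec:space} deals with the remaining dimensions, where being pinned is of no help.

\begin{theorem}\label{thm:space}
For every $d\ge3$ and every convex body $C\subset\R^d$, we have $\CD(\Tr(C),\delta)=1$ for all $\delta$.
\end{theorem}

\subsection{Related Work}
Cover-decomposability was proved for centrally symmetric convex polygons by Pach~\cite{Pach86}, for triangles by Tardos and T\'oth~\cite{TT07}, and for all convex polygons by P\'alv\"olgyi and T\'oth~\cite{PT10}. Linear bounds are due to Aloupis et al.~\cite{ACC10} in the centrally symmetric case and to Gibson and Varadarajan~\cite{GV11} in general. These proofs cut the plane into cells so small that, within a cell, the polygon looks like a wedge. This step does not apply to curved bodies, and it makes the constants depend on the shape of the polygon. As far as we know, polygons were the only planar convex bodies known to be cover-decomposable.

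We keep the use of duality and a grid from~\cite{Pach86}, and the idea of separating the local families two at a time from~\cite{PT10}. We also use the shallow hitting sets that Smorodinsky and Yuditsky~\cite{SY12} introduced for halfplanes and that Keszegh and P\'alv\"olgyi~\cite{KP19} extended to \emph{ABA-free} hypergraphs. The latter include those defined by translates of an unbounded planar convex set, whose cover-decomposability was first shown in~\cite{PP16}. The main new ingredient is Proposition~\ref{prop:monotone}.

On the negative side, Pach and P\'alv\"olgyi~\cite{PP16} proved the conclusion of Theorem~\ref{thm:neg} for planar bodies that have two parallel supporting lines with positive curvature at the points of tangency. They realize a hypergraph of P\'alv\"olgyi~\cite{Pal10} by a recursion near two opposite boundary points. We follow the same plan, with a support-function argument in place of curvature estimates, and we use their lemma for extending a covering to the whole plane. In three dimensions, indecomposable coverings were known for balls~\cite{PTT09} and for polytopes~\cite{Pal10}. Our proof of Theorem~\ref{thm:space} uses the tree hypergraph of Pach, Tardos and T\'oth~\cite{PTT09}.

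If three colours are allowed and one only forbids monochromatic translates with many points, then every planar convex body behaves well~\cite{DP21}. See~\cite{survey} for a recent survey of the area.

\section{Caps and Cups}\label{sec:caps}
For a concave function $F$ on an interval $I$, the \emph{cap} of $F$ is $\{(x,y)\mid x\in I,\ y\le F(x)\}$. The \emph{cup} of a convex function is likewise the region on or above its graph. Throughout this section $P$ is a finite set of points $p=(x_p,y_p)$ with distinct $x$-coordinates. The words ``between'' and ``consecutive'' refer to the left-to-right order.

It is convenient to enlarge slightly the family of sets cut out by translates of a cap. For $a\in\R$, sort the points $p\in P$ with $x_p-a\in I$ by increasing value of
$$h_a(p)=y_p-F(x_p-a),$$
placing the left point first in case of a tie. An \emph{$F$-set} of $P$ is an initial segment of one of these orders. Every translate of the cap meets $P$ in an $F$-set. Every $F$-set contains $F$-sets of all smaller sizes, and its intersection with any $P'\subseteq P$ is an $F$-set of $P'$. The next lemma says that the $F$-sets are ABA-free.

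\begin{lemma}\label{lem:aba}
If $A,A'$ are $F$-sets, no point of $A'\setminus A$ lies between two points of $A\setminus A'$.
\end{lemma}

\begin{proof}
Let $A,A'$ have parameters $a,a'$. It suffices to show that if $a\le a'$, then all of $A\setminus A'$ is to the left of all of $A'\setminus A$. Suppose instead that $q\in A\setminus A'$, $p\in A'\setminus A$ and $x_p<x_q$. The numbers $x_p-a$ and $x_q-a'$ lie between $x_p-a'\in I$ and $x_q-a\in I$, and the two pairs have the same sum. So all four numbers are in $I$, and concavity gives
$$h_a(p)+h_{a'}(q)\le h_a(q)+h_{a'}(p).$$
But $h_a(q)<h_a(p)$ by the rule for ties, and $h_{a'}(p)\le h_{a'}(q)$. This is a contradiction.
\end{proof}

Part (i) of the following proposition is known~\cite{SY12,KP19}. We repeat the argument because we need the additional property (ii), that the hitting sets are sparse in the left-to-right order.

\begin{proposition}\label{prop:sparse}
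For integers $t\ge1$ and $m\ge2t-1$ there are disjoint sets $T_1,\dots,T_t\subseteq P$ such that
\begin{enumerate}[(i)]
\item each $T_i$ meets every $F$-set of size at least $m$;
\item any $N$ consecutive points of $P$ include at most $2+2N/(m-2t+2)$ points of each $T_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call $p$ \emph{extreme} if $\{p\}$ is an $F$-set. Every nonempty $F$-set contains an extreme point. By Lemma~\ref{lem:aba}, an $F$-set with points on both sides of an extreme point contains that point. Let $T_1$ be an inclusion-minimal set of extreme points that meets every $F$-set of size exactly $m$.

Take any three points $p,p',p''$ of $T_1$, from left to right. By minimality some $F$-set $A'$ of size $m$ has $A'\cap T_1=\{p'\}$. Since $p$ and $p''$ are extreme, $A'$ lies strictly between them. This has two consequences.

First, if $N$ consecutive points include $j$ points of $T_1$, then $N\ge\lfloor(j-1)/2\rfloor m$, and so $j\le2+2N/m$. Second, no $F$-set $A$ of size $m$ contains all of $p,p',p''$. For otherwise $A'\setminus A$ would be nonempty and would lie between $p,p''\in A\setminus A'$.

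Thus every $F$-set of size at least $m$ meets $T_1$ and has at least $m-2$ points outside $T_1$. If $t>1$, we obtain the remaining sets by induction, applied to $P\setminus T_1$ with parameters $t-1$ and $m-2$.
\end{proof}

To serve several families at once, we will give each family its own share of the points.

\begin{definition}
Let $c\ge2$ be an integer. Two families $\A,\B$ of planar sets are \emph{$c$-separable} on $P$ if the following holds for every $P'\subseteq P$ and every integer $t\ge1$. The points of $P'$ can be coloured red and blue so that each member of $\A$ with at least $ct$ points of $P'$ has at least $t$ red points, and each member of $\B$ with at least $ct$ points of $P'$ has at least $t$ blue points.
\end{definition}

For example, the family of translates of a cap is $4$-separable from itself. To see this, take $2t$ sets from Proposition~\ref{prop:sparse} with $m=4t$, and make half of them red and half blue.

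We now separate a cap from a cup when they slope in opposite directions. The idea is to compare each point with its near neighbours on the left. If most of them are lower, the point can belong to a small cap only by being close to that cap's leftmost point. If most of them are higher, the same is true for cups. So every point is of only local interest to one of the two families, and a sparse hitting set for the other family does little damage locally.

\begin{proposition}\label{prop:monotone}
Let $F$ be concave and non-increasing on an interval, and let $G$ be convex and non-decreasing on a possibly different interval. Then the translates of the cap of $F$ and the translates of the cup of $G$ are $30$-separable on $P$.
\end{proposition}

\begin{proof}
We may take $P'=P$. Put $m=30t$. Define \emph{$G$-sets} by reflecting in the $x$-axis and taking $(-G)$-sets. It is enough to give $t$ red points to every $F$-set of size exactly $m$, and $t$ blue points to every $G$-set of size exactly $m$.

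The \emph{predecessors} of $p\in P$ are the $2m$ points of $P$ immediately to its left, or all points to its left if there are fewer. Let $X$ be the set of points $p$ that have fewer than $m$ predecessors $q$ with $y_q\le y_p$, and let $Y=P\setminus X$. The \emph{window} of a set $A\subseteq P$ consists of the leftmost point of $A$ and the next $2m-1$ points of $P$, as far as these exist.

Let $A$ be an $F$-set of size $m$ with parameter $a$, and let $p\in A$ be outside the window of $A$. Then $p$ has $2m$ predecessors, none of them to the left of the leftmost point of $A$, so $h_a$ is defined on all of them. Since $F$ is non-increasing, each predecessor $q$ with $y_q\le y_p$ has $h_a(q)\le h_a(p)$ and hence belongs to $A$. There are therefore fewer than $m$ of these, and $p\in X$. In the same way, a point $p$ of a $G$-set of size $m$ that is outside the window has fewer than $m$ predecessors with $y_q\ge y_p$, and so $p\in Y$. To summarize, for an $F$-set $A$ and a $G$-set $B$, both of size $m$,
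\begin{equation}\label{eq:window}
A\cap Y\textrm{ lies in the window of }A,\qquad B\cap X\textrm{ lies in the window of }B.
\end{equation}

Apply Proposition~\ref{prop:sparse} to the $F$-sets of $X$, with parameters $t$ and $15t$, and let $T\subseteq X$ be the union of the $t$ sets obtained. Define $T'\subseteq Y$ in the same way from the $G$-sets of $Y$. A window has at most $60t$ points, so it contains at most
$$t\Bigl(2+\frac{120t}{13t+2}\Bigr)<12t$$
points of $T$, and likewise of $T'$. Colour $T\cup(Y\setminus T')$ red and $T'\cup(X\setminus T)$ blue.

Let $A$ be an $F$-set of size $m$. If $|A\cap X|\ge15t$, then $A$ has at least $t$ points in $T$. Otherwise $|A\cap Y|>15t$, and by \eqref{eq:window} fewer than $12t$ of these points are in $T'$. In both cases $A$ has at least $t$ red points. The argument for $G$-sets is symmetric.
\end{proof}

The last tool combines separations, in the manner of~\cite{PT10}.

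\begin{lemma}\label{lem:combine}
The following hold for separability on $P$.
\begin{enumerate}[(i)]
\item If each of $\A_1,\dots,\A_r$ is $c$-separable from each of $\B_1,\dots,\B_s$, then $\bigcup_i\A_i$ and $\bigcup_j\B_j$ are $c^{rs}$-separable.
\item If $\F_1,\dots,\F_s$ are pairwise $c$-separable, then for every $t\ge1$ there is a partition $P=P_1\uplus\dots\uplus P_s$ such that every member of $\F_j$ with at least $c^{\binom s2}t$ points of $P$ has at least $t$ points of $P_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), by symmetry and induction it suffices to show the following: if $\A_i$ is $c_i$-separable from $\B$ for $i=1,2$, then $\A_1\cup\A_2$ is $c_1c_2$-separable from $\B$. Separate $\A_1$ from $\B$ with parameter $c_2t$. Then recolour the blue points by separating $\A_2$ from $\B$ on them, with parameter $t$. This takes care of the members of $\A_1$ and $\B$ with at least $c_1c_2t$ points. A member of $\A_2$ with at least $c_1c_2t\ge t+c_2t$ points has either $t$ red points or $c_2t$ blue points after the first step, so it has $t$ red points after the second.

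For (ii), use (i) to separate $\F_s$ from $\F_1\cup\dots\cup\F_{s-1}$ with parameter $c^{\binom{s-1}2}t$. Let $P_s$ be the colour class assigned to $\F_s$, and apply induction to the other class.
\end{proof}

\section{Pinned Bodies in the Plane}\label{sec:pinned}
Let $C$ be a planar convex body pinned by a set $Z$ of $n$ points. For a unit vector $e$ let
$$W_e=\{q-\lambda e\mid q\in C,\ \lambda\ge0\}.$$
In coordinates where $e$ points upwards, $W_e$ is a cap and $W_{-e}$ is a cup. The following proposition is the only place where we use $Z$.

\begin{proposition}\label{prop:topbottom}
Suppose no line parallel to $e$ contains two points of $P$. Then the translates of $W_e$ and the translates of $W_{-e}$ are $c_n$-separable on $P$, where $c_n=(4n+1)\,30^{(4n+1)^2}$.
\end{proposition}

\begin{proof}
With $e$ pointing upwards, write $C=\{(x,y)\mid x\in I,\ G(x)\le y\le F(x)\}$. Here $F$ is concave, $G$ is convex, and both are continuous on the compact interval $I$. Let $\Theta$ be the set of slopes of the non-vertical one-sided tangents of $C$ at points of $Z$, so that $|\Theta|\le2n$. Divide $\R$ into at most $4n+1$ \emph{classes}, namely the points of $\Theta$ and the open intervals that remain.

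Let $L$ be one of the open classes. As $Z$ pins $C$, some $z\in Z$ lies on a supporting line with slope in $L$. Suppose this line supports $C$ from above. Since $L$ avoids $\Theta$, all upper supporting lines with slope in $L$ pass through $z$, and none of them is a one-sided tangent there. In particular they touch $C$ only at $z$. Hence the right derivative $F'_+$ takes no value in $L$. If the line supports $C$ from below, the same holds for $G'_+$. So no open class contains values of both $F'_+$ and $G'_+$.

Partition the interior of $I$ into at most $4n+1$ intervals according to the class of the monotone function $F'_+$, and add the endpoints of $I$ to the first and last intervals. This cuts $W_e$ into at most $4n+1$ caps. Cut $W_{-e}$ into cups in the same way, using $G'_+$.

Consider one of the caps and one of the cups. Their classes are different, or else are the same single point. Thus some real $\theta$ lies weakly between the two classes, and $F(x)-\theta x$ and $G(x)-\theta x$ are monotone in opposite directions on the respective intervals. After a shear, and possibly the reflection $x\mapsto-x$, Proposition~\ref{prop:monotone} shows that the translates of this cap are $30$-separable from the translates of this cup.

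By Lemma~\ref{lem:combine}(i), the translates of all the caps are $30^{(4n+1)^2}$-separable from the translates of all the cups. Finally, any translate of $W_e$ or $W_{-e}$ has at least a $1/(4n+1)$ fraction of its points in a single piece.
\end{proof}

It remains to show that $C$ looks locally like one of the sets $W_e$, and that any two local views can be described with the same vertical direction. Being pinned by $n$ points is an affine invariant, and so is $\Tr(C)$. By John's theorem we may thus assume that $C$ contains the disc of radius $1$ about the origin and lies in the disc of radius $2$. For $j=1,\dots,24$, let $\Sigma_j$ be the closed cone of points whose polar angle is between $15j$ and $15j+30$ degrees. Say that $W_e$ \emph{represents} $\Sigma_j$ if $W_e\cap\Sigma_j=C\cap\Sigma_j$.

\begin{claim}\label{claim:sectors}
For all $i,j$ there is a unit vector $e=e_{ij}$ such that $W_e$ represents $\Sigma_i$, and $W_e$ or $W_{-e}$ represents $\Sigma_j$.
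\end{claim}

\begin{proof}
Let $U_j$ be the set of outer unit normals of $C$ at points of the arc $\partial C\cap\Sigma_j$. If $\ip ue\ge0$ for all $u\in U_j$, then this arc lies on the boundary of $W_e$. Every ray from the origin in $\Sigma_j$ then leaves $C$ and $W_e$ at the same point, so $W_e$ represents $\Sigma_j$.

If $u$ is an outer unit normal at $q\in\partial C$, then $\ip uq\ge1$ and $|q|\le2$, so the angle between $u$ and $q$ is at most $60^\circ$. Therefore, if $\Sigma_i$ and $\Sigma_j$ have a ray in common, we can take $e$ on this ray.

Otherwise the two boundary arcs are disjoint. The normal turns monotonically along $\partial C$, so with a suitable origin for angles we have $U_i=[0,\alpha]$ and $U_j=[\beta,\gamma]$, where $\alpha\le\beta\le\gamma\le2\pi$. Both intervals have length at most $150^\circ$. Putting $\phi=\min\{\beta,\pi\}$, we get $U_i\subseteq[\phi-\pi,\phi]$ and $U_j\subseteq[\phi,\phi+\pi]$. So we can take $e$ at angle $\phi-\pi/2$.
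\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
Let $\alpha_n=2\cdot49^2\,c_n^{276}$. By duality, the first statement asks us to $k$-colour a finite set of points so that every translate of $C$ with at least $\alpha_nk$ points receives all colours. We may assume that no two points lie on a line parallel to any $e_{ij}$. Partition the plane into half-open squares of side $1/12$. A translate of $C$ meets at most $49^2$ of them. So it suffices to colour the set $P$ of points in a single square $Q$ in such a way that every translate with at least $2kc_n^{276}$ points of $P$ receives all colours.

Let $\F_j=\{Q\cap(C+v)\mid Q\subseteq\Sigma_j+v\}$. Every nonempty set $Q\cap(C+v)$ belongs to some $\F_j$. Indeed, the diameter of $Q$ is less than $\sin7.5^\circ$. If $Q-v$ meets $\partial C$, then it subtends an angle of at most $15^\circ$ at the origin, and so lies in some $\Sigma_j$. If it does not, then $Q\cap(C+v)=Q$. This set is in $\F_1$, since a $30^\circ$ sector of the unit disc contains a translate of $Q$.

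If $W_e$ represents $\Sigma_j$, then every member of $\F_j$ is the intersection of $Q$ with a translate of $W_e$. By Claim~\ref{claim:sectors}, any two of the families are thus cut out either by translates of one cap, or by translates of $W_e$ and of $W_{-e}$ respectively. In the first case they are $4$-separable on $P$, and in the second case Proposition~\ref{prop:topbottom} applies. So the $24$ families are pairwise $c_n$-separable.

Apply Lemma~\ref{lem:combine}(ii) with $t=2k$, noting that $\binom{24}2=276$. Every member of $\F_j$ with at least $2kc_n^{276}$ points of $P$ then has at least $2k$ points of $P_j$. By Proposition~\ref{prop:sparse}(i) we can $k$-colour $P_j$ so that all these members receive all colours. This proves the first statement.

The second statement follows by the usual compactness argument. Given an $\alpha_nk$-fold covering of the plane by open translates, choose for each closed square of the unit grid finitely many members that meet the square and cover it $\alpha_nk$ times. Each point of the plane lies in finitely many chosen members, so the requirement that it be covered in all $k$ colours involves only finitely many of them. Any finite number of these requirements can be met, by the first statement. By compactness of the space of colourings, all can be met together. The members not chosen are coloured arbitrarily.
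\end{proof}

\section{Bodies That Are Not Pinned}\label{sec:unpinned}
In this section $C\subset\R^d$ is a convex body that is not pinned. We will construct an indecomposable covering of points clustered near two opposite boundary points $z,z'$. Each step of the construction uses a pair of short vectors with the properties in the next lemma.

For any finite $Z\subseteq\partial C$, the unit vectors $u$ for which both supporting hyperplanes orthogonal to $u$ miss $Z$ form a nonempty open set. For almost every $u$, each of these hyperplanes touches $C$ in a single point, because the support function is differentiable almost everywhere (see~\cite{Sch14}). So we can successively choose unit vectors $u_i$ such that $\ip{\cdot}{u_i}$ has a unique maximizer $z_i$ and a unique minimizer $z_i'$ on $C$, and all the points $z_1,z_1',z_2,z_2',\dots$ are distinct. Passing to a subsequence, we may assume that
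$$u_i\to u,\qquad z_i\to z,\qquad z_i'\to z',$$
and that $z_i\ne z$ and $z_i'\ne z'$ for all $i$. Then $z$ maximizes and $z'$ minimizes $\ip{\cdot}{u}$ on $C$. Put $D=C-z$ and $D'=C-z'$.

\begin{lemma}\label{lem:step}
There are arbitrarily short vectors $a,b$ such that
$$a\in(\interior D)\setminus D',\qquad b\in(\interior D')\setminus D,\qquad \pm(b-a)\notin D\cup D'.$$
\end{lemma}

\begin{proof}
The hyperplane $u^\perp$ separates $D$ from $D'$, so each of them misses the interior of the other. The third condition is open. It therefore suffices to verify it for $a_i=z_i-z\in D$ and $b_i=z_i'-z'\in D'$, for infinitely many $i$, and then to move these vectors slightly into the interiors. We have
\begin{equation}\label{eq:support}
\max_{y\in D}\ip y{u_i}=\ip{a_i}{u_i}>0>\ip{b_i}{u_i}=\min_{y\in D'}\ip y{u_i}.
\end{equation}
Hence $a_i-b_i\notin D$ and $b_i-a_i\notin D'$.

For the other two exclusions, let $L$ be a linear subspace of least dimension that contains both $a_i$ and $b_i$ for infinitely many $i$, and keep only those $i$. By \eqref{eq:support} the orthogonal projection of $u_i$ to $L$ is nonzero. Normalize these projections and pass to a subsequence along which they converge to a unit vector $u^*\in L$. Since $a_i,b_i\to0$, it follows from \eqref{eq:support} that $\ip{\cdot}{u^*}$ is non-positive on $D\cap L$ and non-negative on $D'\cap L$. By the minimality of $L$, for large $i$ the vectors $a_i,b_i$ are not both orthogonal to $u^*$. So $\ip{b_i-a_i}{u^*}>0$, which gives $b_i-a_i\notin D$ and $a_i-b_i\notin D'$.
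\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:neg}]
Let $h=2\delta-1$. The points $2z-z'$ and $2z'-z$ are outside $C$; let $\epsilon_0>0$ be smaller than their distances from $C$. For $t=1,\dots,h$ in turn, choose $a_t,b_t$ from Lemma~\ref{lem:step} and put $w_t=b_t-a_t$. Let $\epsilon_t>0$ be smaller than the distance from each of $a_t,b_t,w_t,-w_t$ to $\partial D\cup\partial D'$. By taking each new pair short enough we ensure that
\begin{equation}\label{eq:scales}
\sum_{j>t}(|a_j|+|b_j|)<\epsilon_t/2\qquad\textrm{for }t=0,\dots,h.
\end{equation}

For a $0$-$1$ word $\sigma$ of length at most $h$, let $s_\sigma=\sum_j\sigma_jw_j$. For each $t\in\{1,\dots,h\}$ and each word $\sigma$ of length $t-1$ we take the translate
$$C_\sigma=C+s_\sigma-a_t.$$
Let $\lambda$ be a word of length $h$, and put $y=s_\lambda-s_\sigma+a_t$. Then $C_\sigma$ contains $z+s_\lambda$ if and only if $y\in D$, and it contains $z'+s_\lambda$ if and only if $y\in D'$. By \eqref{eq:scales} there are three cases:
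\begin{itemize}
\item if $\lambda$ begins with $\sigma0$, then $y$ is within $\epsilon_t$ of $a_t$, so $y\in(\interior D)\setminus D'$;
\item if $\lambda$ begins with $\sigma1$, then $y$ is within $\epsilon_t$ of $b_t$, so $y\in(\interior D')\setminus D$;
\item if $\lambda$ first differs from $\sigma$ in position $j<t$, then $y$ is within $\epsilon_j$ of $w_j$ or $-w_j$, so $y\notin D\cup D'$.
\end{itemize}
Thus $z+s_\lambda$ is covered once for each $0$ in $\lambda$, and $z'+s_\lambda$ is covered once for each $1$. Define $v_\lambda=z+s_\lambda$ if $\lambda$ has at least $\delta$ zeros, and $v_\lambda=z'+s_\lambda$ otherwise. Every point of $V=\{v_\lambda\mid\lambda\in\{0,1\}^h\}$ is covered at least $\delta$ times.

Now colour the translates red and blue. Starting from the empty word, repeatedly extend the current word $\sigma$ by $0$ if $C_\sigma$ is red and by $1$ if it is blue. For the resulting word $\lambda$, all translates containing $z+s_\lambda$ are red and all translates containing $z'+s_\lambda$ are blue. So one of the colours fails to cover $v_\lambda$.
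\end{proof}

\subsection{Covering the Whole Plane}
To complete the construction when $d=2$, we must cover the rest of the plane without touching $V$. We use the following result.

\begin{fact}[Pach \& P\'alv\"olgyi {\cite[Lemma~4.3]{PP16}}]\label{fact:exposed}
Consider finitely many translates of a bounded open convex set in the plane whose closure has a unique topmost and a unique bottommost point. Suppose that the topmost and bottommost points of each of them lie outside the closures of all the others. Then their union contains no further translate of the set.
\end{fact}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:neg}]
For $\lambda\ne\mu$, each of the points $z+v_\mu-v_\lambda$ and $z'+v_\mu-v_\lambda$ has the form $q+s_\mu-s_\lambda$ with $q\in\{z,z',2z-z',2z'-z\}$. By \eqref{eq:scales}, the vector $s_\mu-s_\lambda$ is shorter than $\epsilon_0$ and is within $\epsilon_j$ of $\pm w_j$ for some $j$. Hence both points lie outside $C$.

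Place the origin in the interior of $C$. For $i$ large and $\kappa>1$ close to $1$, the points $\kappa z_i+v_\mu-v_\lambda$ and $\kappa z_i'+v_\mu-v_\lambda$ lie outside $\kappa C$ for all $\lambda\neq\mu$. This says that the sets $v-\interior(\kappa C)$, for $v\in V$, satisfy the hypothesis of Fact~\ref{fact:exposed} with $u_i$ as the upward direction.

So for every $y\notin V$ there is a point $p\in y-\interior(\kappa C)$ that lies in none of these sets. Equivalently, $p+\interior(\kappa C)$ contains $y$ and misses $V$. Since $\interior(\kappa C)=\interior C+(\kappa-1)\interior C$, the point $y$ lies in infinitely many translates of $\interior C$ that miss $V$. Adding all translates of $\interior C$ that miss $V$ to the sets $\interior C_\sigma$ gives a $\delta$-fold covering of the plane that does not split.
\end{proof}

\section{Higher Dimensions}\label{sec:space}
It suffices to prove Theorem~\ref{thm:space} for $d=3$, since in higher dimensions we can work in a three-dimensional section through an interior point of $C$. By Theorem~\ref{thm:neg} we may also assume that $C$ is pinned. We will find two corners of $C$ that together realize the tree hypergraph of~\cite{PTT09}, one supplying the sibling sets and the other the paths.

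For $z\in\partial C$ let $K_z$ be the closure of the cone generated by $C-z$, and let $N_z$ be its polar, the cone of outer normals at $z$. The cone $N_z$ contains no line. A ray of $N_z$ is \emph{exposed} if it is the intersection of $N_z$ with a supporting plane. By Straszewicz's theorem (see~\cite{Sch14}), $N_z$ is the closed convex hull of its exposed rays.

\begin{lemma}\label{lem:corners}
If $C\subset\R^3$ is pinned, then there are $z,z'\in\partial C$, a vector $e$ spanning an exposed ray of $N_z$, and vectors $a,w$ such that
$$\pm w\notin K_z\cup K_{z'},\qquad \ip we=0,\qquad a\in(\interior K_{z'})\setminus K_z,\qquad\ip ae<0.$$
\end{lemma}

\begin{proof}
Let $Z$ be an inclusion-minimal finite set that pins $C$. The closed cones $\pm N_z$, for $z\in Z$, cover $\R^3$. By minimality each of them has nonempty interior, and $N_z\not\subseteq-N_{z'}$ for all $z,z'\in Z$. (For $z=z'$ this holds because $N_z$ contains no line.)

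Let $S$ be the set of unit vectors in $\bigcup_{z\in Z}N_z$. The infinite closed sets $S$ and $-S$ cover the sphere. As a finite set cannot disconnect the sphere, $S\cap(-S)$ is infinite. So there are $z,z'\in Z$ such that the intersection of $N=N_z$ and $M=-N_{z'}$ has dimension at least $2$.

Next we find a vector $e\notin M$ spanning an exposed ray of $N$, and a plane $\Pi$ through $0$ and $e$ that meets both $\interior N$ and $\interior M$. If these interiors have a common point, take any exposed ray of $N$ outside $M$ and let $\Pi$ pass through that point. Otherwise some plane $H$ separates $N$ from $M$, and $N\cap M$ contains a neighbourhood in $H$ of some point $x\neq0$. Take $e\notin H$ on an exposed ray of $N$, so that $e\notin M$. For small $\epsilon>0$ we have $x+\epsilon e\in\interior N$ and $x-\epsilon e\in\interior M$, so the span of $e$ and $x$ serves as $\Pi$.

Let $w$ be a normal vector of $\Pi$. Then $\ip we=0$, and $\ip{w}{\cdot}$ takes both signs on $N_z$ and on $N_{z'}$. Hence $\pm w\notin K_z\cup K_{z'}$. Since $-e\notin N_{z'}$, there is $a\in\interior K_{z'}$ with $\ip ae<0$. Finally, $a$ has positive inner product with every nonzero vector of $M$. Some such vector lies in $N$, so $a\notin K_z$.
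\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:space}]
Take $z,z',e,a,w$ from Lemma~\ref{lem:corners}, and write $K=K_z$ and $K'=K_{z'}$. As $e$ spans an exposed ray, there is a vector $g$ such that $\ip g{\cdot}\le0$ on $N_z$, with equality exactly on that ray. By compactness of the set of unit vectors in $N_z$,
\begin{equation}\label{eq:flat}
\textrm{if }\ip ye<0,\textrm{ then }y+\lambda g\in\interior K\textrm{ for all large }\lambda.
\end{equation}
On the other hand, if $\ip ye>0$ then $y+\lambda g\notin K$ for every $\lambda$.

Let $\Phi_h$ be the forest consisting of $\delta$ complete $\delta$-ary trees with $h$ levels of vertices. Its \emph{sibling sets} are the set of roots and the sets of children of the non-leaf vertices. Its \emph{paths} are the vertex sets of its root-to-leaf paths. We regard $\Phi_0$ as having no vertices, no sibling sets and one empty path. We show by induction that the vertices of $\Phi_h$ can be placed in $\R^3$ so that each sibling set is cut out by a translate of $K$ and each path by a translate of $K'$, with no vertex on the boundary of any of these cones. For $h=0$ this is trivial.

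For the inductive step, fix $\eta>0$ so small that $\ell w+\eta a\notin K\cup K'$ for all integers $\ell$ with $0<|\ell|\le\delta$. Put the new roots at $jw$, for $j=1,\dots,\delta$. For each $j$, shrink a copy of the previous configuration, including the apexes of its cones, into a sufficiently small neighbourhood of $jw-\eta a$.

Seen from an apex in copy $j$, root $j$ is at approximately $\eta a\in(\interior K')\setminus K$. For $i\ne j$, root $i$ and the vertices of copy $i$ are at approximately $(i-j)w+\eta a$ and $(i-j)w$, which are outside $K\cup K'$. So each translate of $K'$ in copy $j$ gains root $j$ and nothing else, while the translates of $K$ gain nothing.

It remains to cut out the set of new roots. They satisfy $\ip{\cdot}{e}=0$, and all other vertices satisfy $\ip{\cdot}{e}>0$ because $\ip ae<0$. Choose $y_0$ so that $\ip{y_0}e$ is positive but smaller than the value at any of the other vertices. By \eqref{eq:flat}, for large $\lambda$ the cone $K+y_0-\lambda g$ has the roots in its interior and contains no other vertex. This completes the induction.

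For large $\lambda$, the body $\lambda(C-z)\subseteq K$ contains any given finite subset of $\interior K$, and similarly for $z'$ and $K'$. After rescaling, the sibling sets and paths of $\Phi_\delta$ are therefore cut out by translates of $C$. They all have size $\delta$. In any red-blue colouring of the vertices, either some sibling set is entirely blue, or we can follow red vertices from a root to a leaf. So this hypergraph has no polychromatic $2$-colouring, and its dual shows that $\CD(\Tr(C),\delta)=1$.
\end{proof}

\section{Open Problems}
The constant $\alpha_n$ in Theorem~\ref{thm:pos} must tend to infinity with $n$, even for polygons~\cite{PP16}, but our bound is surely far from the truth. Can $\alpha_n$ be taken polynomial in $n$?

In the \emph{sensor cover} problem each translate has a duration, and the aim is to schedule the translates so that all points stay covered for as long as possible (see~\cite{BPRS13}). For convex polygons, Gibson and Varadarajan~\cite{GV09} achieve a constant fraction of the minimum duration-weighted degree. We do not know whether this extends to all pinned planar bodies.

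Two questions about infinite coverings also remain. Theorem~\ref{thm:space} produces indecomposable coverings of finite sets; can they always be taken to cover all of $\R^d$? And does the second statement of Theorem~\ref{thm:pos} hold for closed translates, when the covering need not be locally finite?

\end{document}
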